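\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bfH}{{\mathbf H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\con}{\operatorname{con}}
\newcommand{\covol}{\operatorname{covol}}

\begin{document}

\title{Lattice envelopes without irreducibility or compact generation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the structure theorem of Bader, Furman and Sauer for lattice envelopes to reducible groups and to envelopes that are not compactly generated, and we describe the lattices that appear when its other two hypotheses are dropped. The main new tool is a splitting theorem for totally disconnected groups in which a product with a simple $p$-adic factor has finite covolume. As an application we find all lattice envelopes of $\PSL_n(\bbQ)$.
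\end{abstract}

\maketitle

\section{Introduction}

A locally compact group $G$ that contains a countable group $\Gamma$ as a lattice is a \emph{lattice envelope} of $\Gamma$. Bader, Furman and Sauer announced in~\cite{BFS15}, and proved in~\cite[Theorem~A]{BFS20}, a trichotomy for the \emph{compactly generated} envelopes of groups with the following three properties.
\begin{itemize}[leftmargin=4em]
\item[(Irr)] $\Gamma$ is not virtually isomorphic to a product of two infinite groups.
\item[(CAF)] Every amenable commensurated subgroup of $\Gamma$ is finite.
\item[(NbC)] In every quotient of $\Gamma$ by a finite normal subgroup, if a normal subgroup $N$ and a commensurated subgroup $M$ intersect trivially, then $N$ commutes with a finite index subgroup of $M$.
\end{itemize}
Up to \emph{virtual isomorphism}, that is, up to passing to open subgroups of finite index in $G$ and $\Gamma$ and dividing out compact normal subgroups, such an embedding is an irreducible lattice in a semi-simple Lie group, an $S$-arithmetic lattice up to tree extension, or a lattice in a totally disconnected group.

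We determine what happens without these four hypotheses. In place of (CAF) we mostly use the much weaker condition
\begin{itemize}[leftmargin=4em]
\item[(Z)] No commensurated subgroup of $\Gamma$ is isomorphic to $\bbZ^n$ with $n\ge1$.
\end{itemize}
Locally compact groups are assumed second countable. This loses nothing, since an envelope of a countable group is second countable modulo a compact normal subgroup. We write $G^\circ$ for the identity component and $R(G)$ for the amenable radical, and \emph{tdlc} stands for totally disconnected locally compact.

We first describe the model lattices. Let $K_1,\dots,K_r$ be number fields, $r\ge0$, and let $\bfH_i$ be a connected, adjoint, absolutely simple $K_i$-group that is isotropic at some infinite place. Let $L_i$ be the identity component of the product of the groups $\bfH_i(K_{i,v})$ over these infinite places. Let $S_i$ be a set of finite places at which $\bfH_i$ is isotropic, possibly empty or infinite, and put $S=\bigsqcup S_i$. For $v\in S_i$ let $H_v=\bfH_i(K_{i,v})$, and let $H_v^+$ be the subgroup generated by the unipotent elements. Let $A$ be a closed subgroup of the restricted product with
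\[
A^+:={\prod_{v\in S}}'H_v^+\ <\ A\ <\ {\prod_{v\in S}}'H_v .
\]
Finally, let $\Delta$ be a lattice in a possibly trivial, connected, center-free semi-simple Lie group $L_0$ without compact factors, and put $L=L_0\times\dots\times L_r$. A lattice $\Lambda<L\times A$ is \emph{standard} if it lies in the diagonally embedded group $\Delta\times\prod\bfH_i(K_i)$, projects densely to $A$, and is commensurable with
\[
\Bigl(\Delta\times\prod\bfH_i(\calO_{S_i})\Bigr)\cap(L\times A).
\]
If $S$ is finite, $\Lambda$ is virtually a product of irreducible lattices in Lie groups and of $S_i$-arithmetic lattices.

Let $X_v$ be the Bruhat--Tits building of $H_v$, with a base vertex $o_v$ that is fixed by $\bfH_i(\calO_v)$ for almost all $v$. Let $\Aut(X_S)$ be the group of automorphisms of the disjoint union $X_S=\bigsqcup X_v$ that send almost every base vertex to a base vertex. The stabilizer of the set of base vertices is compact for pointwise convergence, as each isomorphism type occurs among the $X_v$ only finitely often. We declare it open. A \emph{tree extension} of $A$ is a closed subgroup $J<\Aut(X_S)$ that contains $A$ cocompactly. The name comes from~\cite{BFS15}: the index of $H_v^+$ in $\Aut(X_v)$ is finite unless $X_v$ is a tree.

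\begin{theorem}\label{thm:main}
Let $\Gamma$ be any lattice in any locally compact group $G$, and let $L=G^\circ/R(G^\circ)$. After passing to an open subgroup of finite index in $G$, there is a standard lattice $\Lambda<L\times A$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The group $G_1=\overline{\Gamma G^\circ}$, which has finite covolume in $G$, admits a continuous surjection $\Phi\colon G_1\to L\times A$ that extends $G^\circ\to L$ and maps $\Gamma$ onto $\Lambda$. The identity component of $\ker\Phi$ is amenable, and $N=\Gamma\cap\ker\Phi$ is a lattice in $\ker\Phi$. If $G$ is compactly generated, then $S$ is finite.
\item If $\Gamma$ satisfies \textup{(Z)}, then $R(G^\circ)$ is compact. After dividing it out, $G=L\times D$ with $D$ totally disconnected, and $N$ is normal in $G_1$ and cocompact in $\ker\Phi$.
\item If in addition $\Gamma$ satisfies \textup{(NbC)}, then $\Phi$ extends to a continuous surjection $G'\to L\times J$, where $J$ is a tree extension of $A$. Here $G'$ is an intersection of open finite index subgroups of $G$, and it has finite index if $S$ is finite. The kernel is totally disconnected and contains $N$ as a lattice.
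\item If $\Gamma$ satisfies \textup{(Z)} and $N$ is finite, then the conclusion of \textup{(c)} holds with $G'=G$ and with compact kernel.
\end{enumerate}
\end{theorem}

Part (b) says that every lattice satisfying (Z) arises from a standard one in three moves. One lifts $\Lambda$ to a compact extension $G_1/N$ of $L\times A$, takes the preimage in a covering group $G_1$, and enlarges $G_1$ to a group in which it has finite covolume. Conversely, these moves always produce lattices. The examples of Burger--Mozes and Caprace--Monod that violate (NbC), see~\cite[\S2]{BFS20}, are of this form, so in general $\Phi$ does not extend to $G$.

For compactly generated envelopes, dropping (Irr) produces nothing but products.

\begin{theorem}\label{thm:product}
Let $\Gamma$ satisfy \textup{(CAF)} and \textup{(NbC)}, and let $G$ be a compactly generated lattice envelope. Up to virtual isomorphism, $\Gamma=\Lambda\times N$ and $G$ is a closed cocompact subgroup of $(L\times J)\times D_0$. Here $\Lambda<L\times A$ is a standard lattice with $S$ finite, $J$ is a tree extension of $A$, and $N$ is a lattice in a tdlc group $D_0$. The intersections of $G$ with $L\times J$ and with $D_0$ are cocompact in these groups.
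\end{theorem}

Adding (Irr) gives back the trichotomy. Without compact generation, (Irr) has to be replaced by the condition
\begin{itemize}[leftmargin=4em]
\item[(Irr$^+$)] No quotient of a finite index subgroup of $\Gamma$ by a finite normal subgroup has two commuting infinite normal subgroups.
\end{itemize}

\begin{corollary}\label{cor:tri}
Let $\Gamma$ satisfy \textup{(Z)}, \textup{(NbC)} and \textup{(Irr$^+$)}. Then every lattice embedding of $\Gamma$, compactly generated or not, is virtually isomorphic to one of the following:
\begin{enumerate}
\item an irreducible lattice in a center-free semi-simple Lie group without compact factors;
\item a standard lattice with $r=1$, $L_0=1$ and $S\neq\emptyset$, embedded in $L\times J$ for a tree extension $J$;
\item a lattice in a totally disconnected group.
\end{enumerate}
\end{corollary}

The corollary applies, for instance, to all countable linear groups with simple Zariski closure. They satisfy (CAF) and (NbC) by~\cite[Theorem~1.4]{BFS20}, and (Irr$^+$) because their infinite normal subgroups are Zariski dense. The next example shows that compact generation cannot simply be deleted from the original trichotomy.

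\begin{example}
Let $\Lambda<\PGL_2(\bbQ)$ consist of the classes with positive determinant, and let $A$ be its closure in $\prod'_p\PGL_2(\bbQ_p)$. The parities of the valuations of the determinant define a locally constant homomorphism $\delta\colon A\to\bigoplus_p\bbZ/2$. It maps $\Lambda$ onto $\bigoplus_p\bbZ/2$ with kernel $\PSL_2(\bbQ)$. Let $F<\PGL_2(\bbQ)$ be free of infinite rank, let $\chi\colon F\to\bigoplus_p\bbZ/2$ be a surjection, and put
\[
E=\{(x,f)\in A\times F:\delta(x)=\chi(f)\},\qquad \Gamma=E\cap(\Lambda\times F).
\]
Since $E$ is open in $A\times F$, the group $\Gamma$ is a lattice in $\PSL_2(\bbR)\times E$. It is Zariski dense in $\PGL_2\times\PGL_2$, so it satisfies (CAF) and (NbC). It also satisfies (Irr). Indeed, two commuting infinite subgroups that generate a finite index subgroup would lie in the two simple factors, hence in $\PSL_2(\bbQ)\times\ker\chi$, which has infinite index. But the projection of $\Gamma$ to $\PSL_2(\bbR)$ has infinite kernel, so the embedding is of none of the types (1)--(3).
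\end{example}

Parts (c) and (d) of Theorem~\ref{thm:main}, and Theorem~\ref{thm:product}, rest on the following splitting theorem. Its basic case is $E=H^+\times N$ with an arbitrary group $N$. We write $\con(a)=\{g: a^nga^{-n}\to1\}$ for the contraction group of $a$.

\begin{theorem}\label{thm:split}
Let $\bfH$ be a connected, adjoint, absolutely simple, isotropic group over a finite extension $k$ of $\bbQ_p$. Let $H=\bfH(k)$ and let $X$ be its building. Let $E$ be a closed subgroup of finite covolume in a tdlc group $D$, and let $\varphi\colon E\to H$ be a continuous homomorphism. Suppose that $E$ has a closed normal subgroup $F$ such that $\varphi(F)=H^+$ and $F\cap\ker\varphi$ is amenable. Then:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\varphi$ extends to a continuous homomorphism $\rho\colon D_1\to\Aut(X)$ on an open finite index subgroup $D_1<D$ containing $E$.
\item If $R(D)=1$, then for a suitable $a\in F$ the closed subgroup $T$ generated by $\con(a)$ and $\con(a^{-1})$ contains $F$ and is normal in $D_1$, and $\rho|_T$ is injective and proper.
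\end{enumerate}
\end{theorem}

Parts (a) and (b) of Theorem~\ref{thm:main} are obtained by combining known methods. Breuillard--Gelander~\cite{BG} showed that the image of $\Gamma$ in $L$ lies between a lattice and its commensurator. Arithmeticity of lattices in $L\times D$ is due to Caprace--Monod~\cite[Theorem~5.18]{CM2} for finitely generated irreducible lattices, and to Bader--Furman--Sauer~\cite{BFS19} for lattices with dense projections that inject into $L$. The role of commensurated free abelian subgroups was pointed out by Margolis~\cite{Margolis} for uniform lattices. The use of (NbC) to control the centralizer of $N$, and of quasi-isometric rigidity to recognize a building, follows~\cite{BFS15,BFS20}.

The main new ingredient is Theorem~\ref{thm:split}. It treats one place at a time, so it needs no finiteness assumption on $S$ or on $N$. We do not classify lattices in totally disconnected groups, nor, when (Z) fails, the lattices $N<\ker\Phi$.

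\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:product}}

We use the following facts from~\cite[1.6 and 1.13]{Rag}. A lattice is a lattice in every closed subgroup containing it, and such a subgroup has finite covolume. A lattice with discrete image in $G/B$, for $B$ closed and normal, meets $B$ in a lattice. Also, a lattice meets every open subgroup in a lattice.

Let $H$ and $X$ be as in Theorem~\ref{thm:split}. The group $H^+$ is simple and open, $H/H^+$ is finite abelian, and every non-trivial subgroup of $H$ normalized by $H^+$ contains $H^+$~\cite[I.1.5, I.2.3]{Mar}. In particular $A$ has no non-trivial compact normal subgroup. Proper open subgroups of $H^+$ are compact~\cite{Pra}, and therefore:
\begin{itemize}
\item[(P)] every non-trivial continuous homomorphism from $H^+$ to a tdlc group is proper.
\end{itemize}
The action of $H^+$ on $X$ is proper, cocompact and minimal, with no fixed point at infinity. No non-trivial automorphism of $X$ has bounded displacement.

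\begin{lemma}\label{lem:cocompact}
Let $B$ be a closed unimodular subgroup of finite covolume in a tdlc group $J$. If the compact open subgroups of $B$ have bounded Haar measure, then $B$ is cocompact.
\end{lemma}

\begin{proof}
The group $J$ is unimodular. For a compact open $U<J$, the $U$-orbit of $gB$ has measure $\mu_J(U)/\mu_B(B\cap g^{-1}Ug)$. This is bounded below, so there are finitely many orbits.
\end{proof}

A \emph{boundary} is a minimal, strongly proximal compact space. Amenable normal subgroups act trivially on boundaries, and the kernel of the action of $D$ on its Furstenberg boundary is $R(D)$~\cite{Fur}. By second countability, some metrizable quotient of that boundary has the same kernel. The next lemma is well known.

\begin{lemma}\label{lem:boundary}
Let $E$ be a closed subgroup of finite covolume in a locally compact group $D$. Every metrizable $D$-boundary $Z$ is an $E$-boundary. In particular $R(E)<R(D)$.
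\end{lemma}

\begin{proof}
Let $\mathcal C$ be a non-empty, closed, convex, $E$-invariant set of probability measures on $Z$. The averages over $D/E$ of the measurable families with $\mu_{dE}\in d\mathcal C$ form a non-empty, compact, convex, $D$-invariant set. This set contains every Dirac mass $\delta_z$. As $\delta_z$ is extreme, $\delta_z\in d\mathcal C$ for almost every $dE$, and then for all $d$ because $\mathcal C$ is closed. So $\mathcal C$ contains all probability measures.
\end{proof}

\begin{lemma}\label{lem:building}
Let $H^+$ be a closed subgroup of finite covolume in a tdlc group $J$. Then $H^+$ is cocompact, and its action on $X$ extends to a continuous proper action of $J$. If $J$ also acts continuously, properly and cocompactly on the building $X'$ of a group of the same kind as $H$, then there is a unique $J$-equivariant isomorphism $X\to X'$.
\end{lemma}

\begin{proof}
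The group $H^+$ has finitely many conjugacy classes of maximal compact subgroups, so it is cocompact by Lemma~\ref{lem:cocompact}. Hence $J$ is compactly generated and quasi-isometric to $X$.

Suppose that $X$ has rank at least two. By Kleiner--Leeb~\cite[Theorem~1.1.3]{KL}, every quasi-isometry from $X$ to $X$ or $X'$ is close to a unique isomorphism, at a distance that depends only on its constants. So left translation on $J$ induces a homomorphism $\rho\colon J\to\Aut(X)$ extending the action of $H^+$. If $g_i\to1$, then $\limsup d(\rho(g_i)x,x)$ is bounded independently of $x$. Every limit point of $\rho(g_i)$ therefore has bounded displacement and is trivial. So $\rho$ is continuous. It is proper since $H^+$ is cocompact.

Suppose that $X$ is a tree. Then $H^+$ contains a free uniform lattice~\cite{Lub}, so $J$ acts continuously, properly and cocompactly on a locally finite tree $Y$ by Mosher--Sageev--Whyte~\cite[Theorem~9]{MSW}. Pass to the minimal subtree and erase the vertices of degree two, so that all degrees are at least three. Since $H^+$ is non-compact and transitive on $\partial Y=\partial X$, its vertex stabilizers are transitive on spheres~\cite[Lemma~3.1.1]{BM}. It has no inversions, being simple. Thus the vertices of $Y$ correspond bijectively to the maximal compact subgroups of $H^+$. Two of these are adjacent exactly when their intersection lies in no third one. The same description holds for $X$ and $X'$, so the three trees are $H^+$-equivariantly isomorphic.

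In both cases the coarsely $J$-equivariant quasi-isometry $X\to X'$ is at bounded distance from a unique isomorphism, which is then $J$-equivariant. Uniqueness holds because an automorphism commuting with $J$ has bounded displacement.
\end{proof}

\subsubsection*{Step~1: The connected part}

The group $L$ is a center-free semi-simple Lie group without compact factors, so $\operatorname{Out}(L)$ is finite. Replace $G$ by the finite index subgroup that acts on $L$ by inner automorphisms. This gives a homomorphism $\pi\colon G\to L$, and $G/R(G^\circ)=L\times D$ with $D=G/G^\circ$. Let $U<D$ be compact open, let $G_U<G$ be its preimage, and put $M=\Gamma\cap G_U$. Then $M$ is a lattice in $G_U$. It is commensurated, and $N=\Gamma\cap\ker\pi$ is normal, also in the original group $\Gamma$.

The kernel of $\pi|_{G_U}$ is amenable. By the generalized Auslander theorem~\cite[Theorem~8.5 of the arXiv version]{BG}, the closure of $\pi(M)$ has amenable identity component. This closure has finite covolume, so by Borel density its identity component is normal in $L$, hence trivial. Thus $\pi(M)$ is a lattice in $L$, commensurated by $\Lambda:=\pi(\Gamma)$.

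Suppose that $R(G^\circ)$ is not compact. We show that (Z) fails. The commensurated subgroup $M\cap N$ is a lattice in the non-compact amenable group $\ker\pi|_{G_U}$, so it is infinite and amenable. Up to a finite kernel and finite index it is a discrete subgroup of a connected Lie group. It is therefore virtually solvable by the Tits alternative. It is virtually polycyclic, because discrete solvable subgroups of connected Lie groups are finitely generated~\cite{Mos}.

Among the torsion-free polycyclic finite index subgroups of $M\cap N$, choose $P$ minimizing the sum of the Hirsch lengths of the terms $P^{(j)}$ of its derived series. If $P'<P$ has finite index, then $P'^{(j)}$ has finite index in $P^{(j)}$ for every $j$. Taking $P'=P\cap\gamma P\gamma^{-1}$ shows that every $P^{(j)}$ is commensurated. The last non-trivial one is isomorphic to some $\bbZ^n$.

\subsubsection*{Step~2: Recognizing the standard lattice}

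Decompose $L$ according to the irreducible factors of $\pi(M)$. Let $L_0$ be the product of the non-arithmetic factors, and let $L_1,\dots,L_r$ be the arithmetic ones, with data $(K_i,\bfH_i)$. By Margulis' commensurator criterion~\cite[IX.6.5]{Mar} and the description of commensurators of arithmetic groups in~\cite[\S3]{BFS19}, we have $\Lambda<\Delta\times\prod\bfH_i(K_i)$, where $\Delta$ is a lattice in $L_0$. Moreover, $\pi(M)$ is commensurable with $\Delta\times\prod\bfH_i(\calO_{K_i})$.

Let $\Lambda_i$ be the projection of $\Lambda$ to $\bfH_i(K_i)$, and let $S_i$ be the set of finite places at which it is unbounded. We use three consequences of strong approximation from~\cite[\S3]{BFS19}:
\begin{itemize}
\item a finite index subgroup of $\Lambda_i$ lies in $\bfH_i(\calO_{S_i})$;
\item the closure of $\Lambda_i$ in $H_v$ contains $H_v^+$ for $v\in S_i$;
\item the closure of a finite index subgroup of $\bfH_i(\calO_{K_i})$ in $\prod'_{S_i}H_v$ contains an open subgroup of $\prod'_{S_i}H_v^+$.
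\end{itemize}
Let $A$ be the closure of $\Lambda$ in $\prod'_SH_v$. By the third statement $A\cap H_v^+$ is open in $H_v^+$, and by the second it is normal. So $A$ contains every $H_v^+$, hence $A^+$.

For a compact open $V<A$, the first statement shows that $\Lambda\cap(L\times V)$ is commensurable with $\pi(M)$. Since $\Lambda(L\times V)=L\times A$, the group $\Lambda$ is a lattice in $L\times A$. It is standard, because the intersection in the definition is discrete and contains a finite index subgroup of $\Lambda$.

The projection of $\Lambda\cap(L\times V)$ to $L$ has covolume $\covol(\Lambda)/\mu_A(V)$. Covolumes of lattices in $L$ are bounded below by the Kazhdan--Margulis theorem~\cite[Chapter~XI]{Rag}. Hence
\begin{equation}\label{eq:vol}
\text{the compact open subgroups of $A$ have bounded Haar measure.}
\end{equation}

\subsubsection*{Step~3: Proof of \textup{(a)} and \textup{(b)}}

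Let $E$ be the closure of the image of $\Gamma$ in $D$, so that $G_1$ is the preimage of $E$. Let $\iota\colon\Gamma\to A$ be the natural map. The closure $V$ of $\iota(M)$ is compact and open, by Step~2. The conjugates of $V$ under the dense subgroup $\iota(\Gamma)$ intersect in a compact normal subgroup, which is trivial. So their finite intersections form a base at the identity. Since $\iota$ maps $\Gamma\cap\gamma G_U\gamma^{-1}$ into $\iota(\gamma)V\iota(\gamma)^{-1}$, it is continuous for the topology pulled back from $D$. It therefore induces a continuous homomorphism $\varphi\colon E\to A$. We have $\varphi(E\cap U)=V$, so $\varphi$ is open and surjective.

Put $\Phi=(\pi,\varphi)$. It is surjective and maps $\Gamma$ onto the discrete group $\Lambda$. Thus $\Gamma\cap\ker\Phi=N$ is a lattice in $\ker\Phi$. The identity component of $\ker\Phi$ lies in $R(G^\circ)$.

Suppose that $G$ is compactly generated. We use a local prime content argument, as in~\cite{CRW}. The group $D$ acts on a connected graph with vertex set $D/U$ and finite degree $m$. Let $W$ be the kernel of this action. The order of the profinite group $U/W$ involves only primes $\le m$. The group $\varphi(E\cap W)$ is compact and normal in $A$, hence trivial, so the same holds for $V$. But $V$ contains an infinite pro-$p$ subgroup whenever $p$ is the residue characteristic of a place in $S$. Hence $S$ is finite. This proves (a).

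Assume (Z). By Step~1 we may divide out $R(G^\circ)$, so that $G=L\times D$ and $\ker\Phi=\ker\varphi$. The discrete subgroup $N=\Gamma\cap D$ is normalized by the projection of $\Gamma$, hence by $E$. A normal lattice is cocompact. This proves (b).

\subsubsection*{Step~4: Using \textup{(NbC)} to act on the buildings}

Choose $U$ so small that $N\cap U=1$. By (NbC) a finite index subgroup of $M$ commutes with $N$. As $M$ projects densely to $E\cap U$, the centralizer $C$ of $N$ in $E$ is open. So $\varphi(C)$ is open and normal in $A$, and therefore contains $A^+$. The group $C\cap\ker\varphi$ is amenable, since it is an extension of an open subgroup of the compact group $\ker\varphi/N$ by the center of $N$.

For $v\in S$ let $\varphi_v\colon E\to H_v$ be the $v$-component of $\varphi$, and put
\[
F_v=C\cap\varphi^{-1}(H_v^+),
\]
where $H_v^+$ is regarded as a subgroup of $A$. Then $\varphi_v(F_v)=H_v^+$ and $F_v\cap\ker\varphi_v=C\cap\ker\varphi$. Theorem~\ref{thm:split} gives open finite index subgroups $D_v\supset E$ and extensions $\rho_v\colon D_v\to\Aut(X_v)$ of $\varphi_v$. So $D'=\bigcap D_v$ acts on $X_S$.

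The following claim proves (c), with $G'=L\times D'$.

\smallskip
\noindent\emph{Claim. Suppose that a closed subgroup $D'\supset E$ of $D$ acts on $X_S$ by automorphisms, with open vertex stabilizers, extending the action of $E$. Then the action is a continuous homomorphism $\rho\colon D'\to\Aut(X_S)$ onto a tree extension $J$ of $A$, and $N$ is a lattice in $\ker\rho$.}
\smallskip

Let $U'<D'$ be compact open, and let $U'_v$ be the stabilizer of the component $X_v$ in $U'$. The open group $\varphi(E\cap U')$ contains $H_v^+\cap\bfH_i(\calO_v)$ for almost all $v$. For almost all $v$ the latter is a hyperspecial parahoric subgroup, whose only fixed point in $X_v$ is $o_v$~\cite[3.9.1]{Tits79}. The compact group $U'_v$ has a fixed point in $X_v$. So $o_v$ is its unique fixed point for almost all $v$.

Applying this to $U'$ and $dU'd^{-1}$, we see that every $d\in D'$ sends almost all base vertices to base vertices. The orbits of $U'$ on $S$ are finite, so $U'$ permutes the $o_v$ with $v$ outside a finite set. Hence an open subgroup of $U'$ preserves the set of base vertices. Thus $\rho\colon D'\to\Aut(X_S)$ is a continuous homomorphism.

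The induced map $A\to D'/\ker\rho$ is proper, since its composition with $\rho$ is. Its image has finite covolume, and is cocompact by~\eqref{eq:vol} and Lemma~\ref{lem:cocompact}. Hence $D'/\ker\rho\to\Aut(X_S)$ is proper, and its image $J$ is a tree extension. The image $\Lambda$ of $\Gamma$ in $L\times J$ is discrete, so $N$ is a lattice in $\ker\rho$. This proves the claim.

\subsubsection*{Step~5: Permuting the places}

Assume (Z) and that $N$ is finite. Then $C$ is open without any appeal to (NbC), so we again have the maps $\rho_v$. Also $\ker\varphi$ is compact. We extend the action on $X_S$ to all of $D$.

We use two results of Caprace--Monod for the irreducible CAT(0) space $X_v$. If a locally compact group acts on $X_v$ continuously, minimally and without fixed point at infinity, then so does every closed subgroup of finite covolume~\cite[Theorem~2.4]{CM2}. If a subgroup of $\Aut(X_v)$ acts in this way, then each of its non-trivial normal subgroups acts minimally and has trivial centralizer~\cite[Theorem~1.10]{CM1}.

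Fix $d\in D$ and $v\in S$. Put $\psi(x)=\rho_v(d^{-1}xd)$ for $x\in dD_vd^{-1}$, and let $E'=E\cap dD_vd^{-1}$. The two results apply to $\psi(E')$. They show first that $\psi$ kills the compact normal subgroup $E'\cap\ker\varphi$. So $\psi|_{E'}$ factors through $A'=\varphi(E')$, which is open of finite index in $A$ and thus contains $A^+$. They show next that $\psi(A')$ is not abelian. As $A'/A^+$ is abelian, $\psi(H_w^+)\ne1$ for some $w\in S$. Finally they show that $\psi$ kills the centralizer of $H_w^+$ in $A'$. Hence $w$ is unique and $\psi|_{E'}$ factors through $\varphi_w$.

Consider the closure of the image of
\[
(\psi,\rho_w)\colon dD_vd^{-1}\cap D_w\to\Aut(X_v)\times\Aut(X_w).
\]
It contains a closed copy of $H_w^+$ with finite covolume, which is cocompact by Lemma~\ref{lem:building}. It acts cocompactly on both buildings, and properly by (P). By Lemma~\ref{lem:building} there is a unique isomorphism $\alpha_{d,v}\colon X_v\to X_w$ such that
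\[
\alpha_{d,v}\circ\rho_v(d^{-1}xd)=\rho_w(x)\circ\alpha_{d,v}
\]
for all $x$ in some open finite index subgroup of $D$.

By uniqueness, the maps $\alpha_d=\bigsqcup_v\alpha_{d,v}$ satisfy $\alpha_{dd'}=\alpha_d\alpha_{d'}$, and $\alpha_{d,v}=\rho_v(d)$ for $d\in D_v$. So the claim of Step~4 applies with $D'=D$. The kernel contains the finite group $N$ as a lattice, so it is compact. This proves (d).

\begin{proof}[Proof of Corollary~\ref{cor:tri}]
If $L=1$, we are in case (3) by (b). Otherwise $M$ is infinite. By Step~4 the centralizer of $N$ in $\Gamma$ is then an infinite normal subgroup, so $N$ is finite by (Irr$^+$), and (d) applies. If $\pi(M)$ were reducible along $L=L'\times L''$, then $\Lambda\cap L'$ and $\Lambda\cap L''$ would contradict (Irr$^+$). So we are in case (1) if $S$ is empty and in case (2) otherwise.
\end{proof}

\subsubsection*{Step~6: Proof of Theorem~\ref{thm:product}}

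By (CAF) the radical $R(G)$ is compact~\cite[Proposition~1.1]{BFS15}, and we divide it out. Then $R(D)=1$. The set $S$ is finite, so $D'$ has finite index in $D$. Let $\rho\colon D'\to J$ be as in Step~4 and put $B=\ker\rho$.

By Lemma~\ref{lem:boundary}, $C\cap\ker\varphi=1$. So $F=\prod F_v=C\cap\varphi^{-1}(A^+)$ is an open subgroup of $E$ isomorphic to $A^+$. The subgroup $FN=F\times N$ is open and cocompact in $E$, hence of finite index. Therefore $\Gamma$ has the finite index subgroup $\Lambda'\times N$, where $\Lambda'=\Gamma\cap(L\times F)$ is a standard lattice in $L\times A^+$.

Let $a_v\in F_v$ and $T_v$ be given by Theorem~\ref{thm:split}(ii). An open subgroup containing $a_v$ contains $\con(a_v^{\pm1})$, so $T_v<D'$. For $w\ne v$ we have $\rho_w(a_v)=1$, so $\rho_w(T_v)=1$. The normal subgroups $T_v$ and $D'\cap\ker\rho_v$ of $D'$ intersect trivially and thus commute.

It follows that $T=\prod T_v$ is a closed normal subgroup of $D'$ that commutes with $B$, and that $\rho|_T$ is injective and proper. Since $\rho(T)\supset A^+$ is cocompact in $J$, the group $T\times B$ is closed and cocompact in $D'$.

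Put $D_0=D'/T$. It contains $B$ as a closed cocompact normal subgroup, so it contains $N$ as a lattice. The homomorphism $D'\to J\times D_0$ is injective. On the cocompact subgroup $T\times B$ it is proper with cocompact image, so the same holds on $D'$. The resulting embedding of $L\times D'$ maps $\Lambda'$ into $L\times J$ and $N$ into $D_0$. \qed

\section{Proof of Theorem~\ref{thm:split}}

Fix a metrizable $D$-boundary $Z$ on which $\bar D=D/R(D)$ acts faithfully, and put $N=\ker\varphi$. The subgroup $E_1=FN=\varphi^{-1}(H^+)$ has finite index in $E$. By Lemma~\ref{lem:boundary}, $Z$ is an $E_1$-boundary and $F\cap N$ acts trivially. So $F$ acts on $Z$ through $H^+$, and this action commutes with $N$. It is non-trivial because $F$ is not amenable. By (P) we may regard $H^+$ as a closed subgroup of $\bar D$, on which $E$ acts by conjugation via $\varphi$.

\subsubsection*{Step~1: The boundary is a product}

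Let $P$ be a minimal parabolic subgroup of $H^+$. It is amenable and cocompact. The subgroups $Q$ of $H^+$ containing $P$ are finite in number and self-normalizing, and $P$ has exactly one fixed point in each $H^+/Q$.

Let $\mu$ be a $P$-invariant probability measure on $Z$. Some sequence $h_in_i\mu$, with $h_i\in H^+$ and $n_i\in N$, converges to a Dirac mass. The measures $n_i\mu$ are $P$-invariant, so we may take the $h_i$ in a compact set. Then a subsequence of $n_i\mu$ converges to a Dirac mass. Hence $P$ fixes a point of $Z$.

Choose $Q\supset P$ maximal such that the fixed point set $Z^Q$ is non-empty. The set $H^+Z^Q$ is closed and $E_1$-invariant, so it equals $Z$. In particular $Q\neq H^+$. By maximality every point of $Z^Q$ has stabilizer exactly $Q$. So, with $\calF=H^+/Q$, the action map
\[
\calF\times Z^Q\to Z
\]
is a continuous bijection, hence a homeomorphism.

Let $p\colon Z\to\calF$ be the first coordinate. If we identify $\calF$ with the set of conjugates of $Q$, then $p(z)$ is the stabilizer of $z$ in $H^+$. So $p$ is $E$-equivariant, with $E$ acting on $\calF$ through $\varphi$.

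As a quotient of $Z$, the space $\calF$ is an $H^+$-boundary. The $H^+$-orbit of a $P$-invariant probability measure on $\calF$ is compact, so it contains a Dirac mass. Therefore the only such measure is the Dirac mass at the $P$-fixed point.

\subsubsection*{Step~2: A finite index subgroup permutes the $H^+$-orbits}

Let $a\in H^+$ be a regular element of a maximal split torus. Its contraction groups $V^\pm=\con_{H^+}(a^{\pm1})$ are opposite maximal unipotent subgroups. They generate $H^+$, and $H=H^+Z_H(a)$~\cite[\S6]{BT}. Let $T_0\supset H^+$ be the subgroup of $\bar D$ generated by $\con_{\bar D}(a)$ and $\con_{\bar D}(a^{-1})$.

If $f\in C(Z)$ is $H^+$-invariant and $c\in\con(a)$, then
\[
\|f\circ c-f\|_\infty=\|f\circ(a^nca^{-n})-f\|_\infty\to0 .
\]
The same holds for $a^{-1}$, so $f$ is $T_0$-invariant. By Step~1 such functions separate the $H^+$-orbits. Hence the $T_0$-orbits on $Z$ are the $H^+$-orbits.

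The normalizer of $T_0$ is open. This is an observation of Reid~\cite[\S3]{Reid}, and we recall the argument. By Willis~\cite{Wil} there is a compact open $U<\bar D$ that is \emph{tidy} for $a$. This means that, with $U_\pm=\bigcap_{n\ge0}a^{\pm n}Ua^{\mp n}$, we have $U=U_+U_-$ and the groups $\bigcup_{n\ge0}a^{\pm n}U_\pm a^{\mp n}$ are closed. Put $U_0=U_+\cap U_-$. By Baumgartner--Willis~\cite[Theorem~3.8]{BW}, $U_\mp\subset\con(a^{\pm1})U_0$. The compact group $U_0$ is normalized by $a$, so it normalizes both contraction groups. Thus $U$ normalizes $T_0$.

The group $E$ also normalizes $T_0$, because $eae^{-1}$ is $H^+$-conjugate to $a$ for every $e\in E$. Let $D_1<D$ be the preimage of the normalizer of $T_0$. It is open and has finite covolume, so it has finite index. It permutes the $H^+$-orbits on $Z$.

\subsubsection*{Step~3: Averaging over $D_1/E$}

We show that $D_1$ also permutes the fibers of $p$. Let $z,z'\in Z^Q$ and let $O=H^+z'$. For $d\in D_1$ the set $d^{-1}O$ is an $H^+$-orbit, so $p$ maps it bijectively onto $\calF$. Hence there is a unique point $s(d)\in O$ with
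\[
p\bigl(d^{-1}s(d)\bigr)=p(d^{-1}z).
\]
By Step~1 the map $s$ is continuous. Since $E$ permutes the fibers of $p$, it descends to $D_1/E$. If $g\in F$ and $\varphi(g)\in P$, then $g$ fixes $z$ and preserves $O$, so $s(gd)=gs(d)$.

The image under $s$ of the invariant probability measure on $D_1/E$ is therefore a $P$-invariant measure on $O\cong\calF$. By Step~1 it is $\delta_{z'}$. The invariant measure has full support, so $s$ is constant. Thus $p(dz)=p(dz')$ for all $d\in D_1$. Any two points in one fiber of $p$ have the form $hz,hz'$ with $h\in H^+$ and $z,z'\in Z^Q$, and the assertion follows.

So $D_1$ acts continuously on $\calF$. Let $J$ be the quotient of $D_1$ by the kernel of this action. The image of $E_1$ in $J$ is a copy of $H^+$. It is closed by (P) and has finite covolume. Lemma~\ref{lem:building} gives a proper homomorphism $J\to\Aut(X)$. Its kernel is compact and normal, so it acts trivially on the boundary $\calF$ and is trivial.

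Let $\rho\colon D_1\to J<\Aut(X)$ be the resulting map. For $e\in E$ the automorphism $\rho(e)^{-1}\varphi(e)$ of $X$ commutes with $H^+$, so it is trivial. This proves (i).

\subsubsection*{Step~4: The normal subgroup $T$}

Assume $R(D)=1$. Then $F=H^+$, and $T=\overline{T_0}$ is normal in $D_1$. An element of $T\cap\ker\rho$ preserves every $H^+$-orbit and every fiber of $p$, so it is trivial. Hence $\rho|_T$ is injective and $\ker\rho$ commutes with $T$. In particular $J$ acts continuously on $T$ by conjugation. It remains to show that $H^+$ is cocompact in $T$.

If $X$ has rank at least two, then $H^+$ is open in $\Aut(X)$~\cite[Corollary~5.9]{Tits74}. It therefore contains $\rho(\con(a^{\pm1}))$, and $T=H^+$.

Let $X$ be a tree, and let $Y<J$ be the pointwise stabilizer of the axis of $a$. It is compact and normalized by $a$, so its action on $T$ preserves the groups $C^\pm=\overline{\con(a^{\pm1})}$. Put $\nu^\pm=C^\pm\cap\rho^{-1}(Y)$. Every element of $C^+$ fixes a ray towards the repelling end of $a$, and $V^+$ is transitive on the other ends. The same holds for $a^{-1}$. Hence
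\[
C^\pm=V^\pm\nu^\pm=\nu^\pm V^\pm .
\]

We claim that $\nu^+$ is compact. As $\bigcup_n a^{-n}U_-a^n$ is closed and contains $\con(a)$, the group $\nu^+$ is the increasing union of the compact subgroups $\nu_n=\nu^+\cap a^{-n}U_-a^n$. By Baire's theorem these are eventually open. For $c\in\nu^+$ the element $ca^{-1}c^{-1}$ lies in the $Y$-orbit of $a^{-1}$, which is compact in $T$. So all the commutators $aca^{-1}c^{-1}$ with $c\in\nu^+$ lie in a single $\nu_m$. If $n\ge m$ and $c\in\nu_{n+1}$, then $aca^{-1}\in\nu_n$, and hence $c\in\nu_n$. Thus $\nu^+=\nu_m$, as claimed. Likewise $\nu^-$ is compact.

The groups $\nu^\pm$ normalize each other and $C^\pm$. So $\nu=\nu^+\nu^-$ is a compact group, and
\[
C^\pm\nu H^+=\nu C^\pm H^+=\nu\,\nu^\pm V^\pm H^+=\nu H^+ .
\]
The closed set $\nu H^+$ therefore contains $T$. Since $\rho$ is proper on $H^+$, it is proper on $T$. \qed

\section{Special cases}

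\subsection{$\Gamma=\PSL_n(\bbQ)$, $n\ge2$}

We show that, up to virtual isomorphism, the envelopes of $\Gamma$ are $\Gamma$ itself and the groups $\PSL_n(\bbR)\times J$, where $J$ is a tree extension of $A^+=\prod'_p\PSL_n(\bbQ_p)$.

The group $\Gamma$ is simple and Corollary~\ref{cor:tri} applies. Case (1) does not occur, as $\Gamma$ is not finitely generated. In case (2), $\Gamma$ is Zariski dense in some $\bfH(K)$. By Borel--Tits~\cite[Theorem~8.1]{BT} we have $\bfH=\PGL_n$, with the usual inclusion of $\Gamma$. Since $\Gamma$ contains a finite index subgroup of $\bfH(\calO_K)$, we get $K=\bbQ$ and $A=A^+$.

In case (3), write the envelope $D$ as an increasing union of compactly generated open subgroups $D_i\supset\PSL_n(\bbZ[1/2])$. Finite subgroups of $\Gamma$ have bounded order, so $\Gamma_i=\Gamma\cap D_i$ is cocompact in $D_i$ by Lemma~\ref{lem:cocompact}. It is thus finitely generated, and by Step~2 of Section~2 it is commensurable with some $\PSL_n(\bbZ[1/m])$. By~\cite[Theorem~B]{BFS20}, every totally disconnected envelope of such a group has a compact open normal subgroup.

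Compact normal subgroups of $D_i$ meet $\Gamma$ trivially, so their measure is at most $\covol(\Gamma)$. Hence there is a largest one, $W_i$. The group $D_j/W_j$ contains $\Gamma_j$ with finite index and has no non-trivial finite normal subgroup. So it embeds in the abstract commensurator of $\Gamma_j$, which is $\Aut(\PGL_n)(\bbQ)$ by superrigidity.

For $i\le j$ the image of $W_i$ in this group is finite and normalized by $\Gamma_i$. It is then centralized by a Zariski dense subgroup of $\PGL_n$, so it is trivial. Thus the $W_i$ increase. Having bounded measure, they stabilize at a compact open normal subgroup of $D$, and the embedding is virtually isomorphic to $\Gamma<\Gamma$.

For $n\ge3$ the tree extensions can be listed. We have $\Aut(X_p)=\PGL_n(\bbQ_p)\rtimes\bbZ/2$, and $A^+$ is normal in $\Aut(X_S)$. Up to finite index, the groups $J$ therefore correspond to the closed subgroups of
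\[
\prod_p\Bigl(\bbZ_p^\times/(\bbZ_p^\times)^n\rtimes\bbZ/2\Bigr).
\]
In contrast with the case of finite $S$, the group $J$ need not lie virtually in $\prod'\PGL_n(\bbQ_p)$, although no $X_p$ is a tree.

\subsection{$\Gamma$ is linear in characteristic zero}

We make no further assumption on $\Gamma$. The radical $R(\Gamma)$ is virtually solvable, so it is Zariski closed in $\Gamma$. Hence $\bar\Gamma=\Gamma/R(\Gamma)$ is linear with trivial amenable radical, and it satisfies (CAF) and (NbC) by~\cite[Theorem~1.4]{BFS20}. We claim that $\bar\Gamma$ is a lattice in $G/R(G)$ for every envelope $G$ of $\Gamma$. Then Theorem~\ref{thm:main}(c) applies to $G/R(G)$, and so does Theorem~\ref{thm:product} if $G$ is compactly generated.

By Lemma~\ref{lem:boundary}, $R(\Gamma)=\Gamma\cap R(G)$. Up to finite index, $G/R(G)=L\times D/R(D)$. Let $U<D/R(D)$ be compact open, and let $M$ be the preimage of $L\times U$ in $\Gamma$. As in Step~1 of Section~2, $\pi(M)$ is discrete, and $M\cap\ker\pi$ is amenable and commensurated. By (CAF) its image in $\bar\Gamma$ is finite. So the image of $M$ in $L\times U$ is discrete, which proves the claim.

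\subsection{$\Gamma$ is torsion-free}

Assume (Z) but not (NbC), and let $G$ be compactly generated. By Theorem~\ref{thm:main}(b) we may take $G=L\times D$. Let $Y$ be a connected, locally finite graph with vertex set $D/U$ on which $D$ acts. Then $G\to L\times\Aut(Y)$ is proper.

The discrete torsion-free group $N$ acts freely on $Y$. So the vertex stabilizers in $\Gamma$ project isomorphically onto lattices in $L$. Their covolumes, one for each orbit, add up to $\covol(\Gamma)/\mu_D(U)$. By the Kazhdan--Margulis theorem there are finitely many orbits.

Thus the standard lattice $\Lambda$ acts on the locally finite graph $N\backslash Y$ with finitely many orbits, and its vertex stabilizers are lattices in $L$. The group $\Gamma$ consists of the pairs $(\lambda,g)\in\Lambda\times\Aut(Y)$ in which $g$ lifts $\lambda$ along the Galois covering $Y\to N\backslash Y$. The examples of Burger--Mozes and Caprace--Monod are built in this way from the universal covering of the $1$-skeleton of a building. In the present setting, their construction accounts for all lattice embeddings once arbitrary graphs and Galois coverings are allowed.

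\end{document}
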